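# THE VALIDITY OF THE WHITHAM EQUATIONS FOR KP-II

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Whitham equations obtained by averaging $\psi\psi^*$ govern exact solutions of KP-II, in every genus and to all orders in $\epsilon$, over times of order $1/\epsilon$. The modulation is assumed smooth and localized. It need not be small, analytic, or nonresonant.

**Contents.** 1. Introduction. 2. Some background. 3. The Whitham equations and formal solutions. 4. Cauchy kernels and a comparison principle. 5. Validity and conclusions.

## 1 INTRODUCTION

Whitham's method [29, 15] describes slow modulations of multiphase waves. Krichever [21] extended it to two space dimensions, in particular to the KP-II equation
$$(4u_t+6uu_x+u_{xxx})_x+3u_{yy}=0. \tag{1.1}$$
Carroll [8, Lemma 7.2, Theorems 7.3 and 7.5] showed that averages built from $\psi\psi^*$, the product of the Baker-Akhiezer (BA) function and its dual, determine the differentials $dp,dE,d\Omega$ and hence the Whitham equations. These derivations are formal and give necessary conditions. They assume that a bounded first correction exists, and they leave open whether any solution of (1.1) behaves as predicted.

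We prove both sufficiency and validity. Take a smooth solution of the genus $g$ Whitham equations which is a localized modulation of a real regular finite-gap wave. We show that it extends to an asymptotic series of all orders (Theorem 3.5), and that an exact solution with the corresponding initial data follows this series (Theorem 5.1, the main result). In particular
$$u^\epsilon=2F_{XX}+2(U\cdot\partial_\zeta)^2\log\theta\big(\epsilon^{-1}S+\zeta\,\big|\,B\big)+O(\epsilon) \tag{1.2}$$
uniformly on space-time regions of size $1/\epsilon$, where $F,S,U,B$ depend on the slow variables.

Among earlier validity theorems we mention those for plane waves of Schrödinger equations [13, 6, 7] and the small dispersion analysis of KdV [10]. For KP, the genus one equations are derived formally in [1, 16]. Formal higher corrections are studied in [22], and formal deformations of finite-gap tau functions are obtained from topological recursion in [5, 3]. The closest rigorous work is by Quastel and Rodriguez. They represent KP-II solutions on the zero background by an Airy path integral, which makes $\log\tau$ monotone in the initial data [23], and they obtain the weak zero dispersion limit [24]. As they note, that limit does not determine the waveform, wavelength, or phase. We know of no earlier proof of (1.2) for two-dimensional modulations, even for $g=1$.

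There are two difficulties. First, inverting the linearized equation on the phase torus produces small divisors. We avoid the inversion by writing $\tau$ as a lattice sum, as in [5]. This gives an overdetermined system whose symbol is computed from $\psi\psi^*$. Second, a direct energy estimate loses a factor $e^{C/\epsilon}$. We replace it by a comparison principle, which extends the monotonicity in [23] to finite-gap backgrounds and to sub- and supersolutions. Barriers are then built from the formal series, in the spirit of the perturbed test functions of [14].

## 2 SOME BACKGROUND

Write $\mathbf x=(x,y,t)$ and $P(\partial)=\partial_x^4+3\partial_y^2+4\partial_x\partial_t$. For $\ell=\log\tau$ put, in Hirota's notation,
$$\mathcal N[\ell]=\frac{P(D)\tau\cdot\tau}{2\tau^2}=\ell_{xxxx}+6\ell_{xx}^2+3\ell_{yy}+4\ell_{xt},\qquad r[\ell]=\partial_x\mathcal N[\ell]. \tag{2.1}$$
If $r[\ell]=0$ then $u=2\ell_{xx}$ solves (1.1).

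Let $\Sigma$ be an M-curve of genus $g\ge1$, that is, a smooth real curve with $g+1$ ovals $\mathbf a_0,\dots,\mathbf a_g$. Choose a point $\infty\in\mathbf a_0$ and a real local coordinate $1/z$ there, and take $\mathbf a_1,\dots,\mathbf a_g$ as $a$-cycles. Let $\omega_j$ be the holomorphic differentials with $a$-periods $2\pi\delta_{ij}$ and $b$-periods $iB_{ij}$. Let $\Omega_k$ be the abelian integrals with zero $a$-periods whose only pole is $z^k$. Near $\infty$,
$$\omega_j=\sum_{k\ge1}U_{kj}z^{-k-1}dz,\qquad \Omega_k=z^k-\sum_{l\ge1}\frac{q_{kl}}{l}z^{-l}.$$
All coefficients are real, $B>0$, and the $b$-periods of $\Omega_k$ are a fixed multiple of $U_k$. For $\vec t=(t_1,t_2,\dots)$ and $a\in\mathbb C^g$ set
$$q(\vec t,a)=\tfrac12\sum q_{kl}t_kt_l+\sum t_kU_k\cdot a+\tfrac12a\cdot Ba,$$
$$\tau^0(\vec t\,)=\sum_{m\in\mathbb Z^g}e^{q(\vec t,im)+im\cdot\zeta}=e^{q(\vec t,0)}\,\theta\Big(\sum t_kU_k+\zeta\,\Big|\,B\Big). \tag{2.2}$$
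This is a tau function of the KP hierarchy for every $\zeta\in\mathbb C^g$ [20, 26]. It is positive for real arguments and gives the real regular finite-gap solutions of KP-II [12].

We identify $\mathbf x$ with $\vec t=(x,y,-t,0,\dots)$. We write $(p,E,\Omega)=(\Omega_1,\Omega_2,-\Omega_3)$, $(U,V,W)=(U_1,U_2,-U_3)$, $\ell^0=\log\tau^0$, and $u^0=2\ell^0_{xx}$.

With $\xi(\vec t,z)=\sum t_kz^k$ and $[h]=(h,h^2/2,\dots)$, the BA functions and the Cauchy kernel (cf. [18] and [8, Section 6]) are
$$\psi=e^{\xi}\frac{\tau^0(\vec t-[1/z])}{\tau^0(\vec t\,)},\qquad \psi^*=e^{-\xi}\frac{\tau^0(\vec t+[1/z])}{\tau^0(\vec t\,)},\qquad \mathcal K(\vec t;w,z)=\frac{\mathbb X(w,z)\tau^0}{(z-w)\tau^0}. \tag{2.3}$$
Here $\mathbb X(w,z)\tau=e^{\xi(\vec t,w)-\xi(\vec t,z)}\tau(\vec t-[1/w]+[1/z])$ and $|z|,|w|>z_0$. We use the following known facts. For (A)-(C) see [9, 2, 26].

**(A)** One has $\psi_y=\psi_{xx}+u^0\psi$ and the bilinear identity $\oint\psi(\vec t,z)\psi^*(\vec t\,',z)\,dz=0$. The Darboux operator $\partial_x-\psi_x(\kappa)/\psi(\kappa)$ sends $\psi(\vec t,z)$ to $-\kappa\,\psi(\vec t-[1/\kappa],z)$, which contains the factor $z-\kappa$.

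**(B)** One has $\mathcal K_x=-\psi(w)\psi^*(z)$ and $\mathcal K_y=\psi(w)\psi_x^*(z)-\psi_x(w)\psi^*(z)$. For finitely many points $w_j\ne z_k$ and constants $c_{ik}$, the function $\tau^0\det\big(\delta_{ij}+\sum_kc_{ik}\mathcal K(w_j,z_k)\big)$ is a tau function.

**(C)** The Laurent coefficients of $\mathcal W^{(k)}(z)=\partial_w^k\mathbb X(w,z)|_{w=z}$ lie in $\widehat{gl}_\infty$, so their formal exponentials preserve tau functions. They are sums of monomials of degree at most $k$ in the $t_j$ and $\partial/\partial t_j$.

**(D)** The bundle $L=K_\Sigma+4\infty$ has degree $2g+2$, and $dp,dE,d\Omega,\omega_1,\dots,\omega_g$ is a basis of $H^0(L)$. A bundle of this degree embeds $\Sigma$ as a projectively normal curve whose ideal $I$ is generated by quadrics [25, 17].

We identify this basis with the partial derivatives in the $g+3$ variables $(\mathbf x,a)$. Then $\mathcal R=\bigoplus_kH^0(L^k)=\mathbb C[\partial]/I$, and $\dim\mathcal R_k=k(2g+2)-g+1$ for $k\ge1$. The homogeneous polynomials of degree $k$ killed by $I_k$ form the space $I_k^\perp=\mathcal R_k^*$.

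**(E)** Let $H$ be the Hessian of $q(\mathbf x,a)$. It is a function on the $(3g+5)$-dimensional manifold $\mathcal M$ of marked M-curves with a point $\infty$ and a 7-jet of $1/z$. Consider a deformation given by a Beltrami differential $\mu$ vanishing near $\infty$, with $z$ fixed. Rauch's formula (cf. [18]) says that $\dot H$ is the functional $s\mapsto c_0\int\mu s$ on $\mathcal R_2$, with a universal constant $c_0\neq0$. Thus $H$ immerses $\mathcal M$, with tangent space $I_2^\perp$.

## 3 THE WHITHAM EQUATIONS AND FORMAL SOLUTIONS

### 3.1 The equations

Let $\mathbf X=(X,Y,T)=\epsilon\mathbf x$ and $\mathcal D=\{X\ge X_1,\ Y\in\mathbb R,\ 0\le T\le T_0\}$. Indices $\alpha,\beta$ run over $X,Y,T$. A *Whitham solution* is a smooth map $\mathfrak m:\mathcal D\to\mathcal M$, with functions $F$ and $S=(S_1,\dots,S_g)$, such that
$$\partial_\alpha\partial_\beta F=H_{\alpha\beta},\qquad \nabla S=(U,V,W), \tag{3.1}$$
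$$(\Omega_Y-E_T)\,dp+(p_T-\Omega_X)\,dE+(E_X-p_Y)\,d\Omega=0. \tag{3.2}$$
Since $H_{\alpha\beta}$ is the average of $\partial_\alpha\partial_\beta\ell^0$, the equations (3.1) consist of averaged conservation laws and the conservation of waves. Equation (3.2) is Krichever's relation [21], [8, Section 3.6]. It does not depend on which coordinate on $\Sigma$ is held fixed in the derivatives. The equations $p_T=\Omega_X$, $p_Y=E_X$, $E_T=\Omega_Y$ of [8], taken at fixed $z$, imply (3.1) and (3.2).

A function on $\mathcal D$ is *localized* if it vanishes for large $X$ and decreases rapidly in $Y$ with all derivatives. A Whitham solution is localized if it differs in this way from a constant one, with $F=q(\mathbf X,0)$ and $S=\partial_aq(\mathbf X,0)$. The constant solution is called the *background*. The range of $\mathfrak m$ is then relatively compact.

**LEMMA 3.1.** *On a compact subset of $\mathcal M$, for small $c>0$, every nonzero real combination of the sections $dp+c\,d\Omega$ and $dE$ of $L$ has $2g+2$ distinct real zeros. The two sections have no common zero.*

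*Proof:* A real differential with zero $a$-periods has at least two zeros on each of $\mathbf a_1,\dots,\mathbf a_g$. Hence $dp$ has no zero on $\mathbf a_0\setminus\infty$. There $dE/dp\sim2z$ changes sign at some point $\mathsf p$. As a section of $L$, $dE$ also vanishes at $\infty$, and this accounts for all its zeros.

For any real $\lambda$, the function $(dp+c\,d\Omega+\lambda\,dE)/dp$ is positive at $\mathsf p$ if $c$ is small. It behaves like $-3cz^2$ at both ends of $\mathbf a_0\setminus\infty$, which gives the remaining two zeros. A common zero of the two sections would be a double zero of some real combination. **QED**

Fix $c$ for a compact neighborhood of the range of $\mathfrak m$. Put $\sigma=T-cX$, $\partial_\sigma=\partial_T$, $\partial_1=\partial_X+c\partial_T$, and $\partial_2=\partial_Y$. Then $\partial_1,\partial_2$ are tangent to the planes $\sigma=$ const.

By (D) the ring $\mathcal R$ is Cohen-Macaulay, hence free over $\mathbb C[\partial_1,\partial_2]$. A dimension count gives a basis of the form
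$$b\in\{1;\ \partial_\sigma,\partial_{a_1},\dots,\partial_{a_g};\ n_1,\dots,n_g\},\qquad \deg n_j=2. \tag{3.3}$$
The Koszul sequence identifies $\mathcal R_2/(\partial_1,\partial_2)\mathcal R_1$ with $H^1(\mathcal O)$, which has the frame dual to the $\omega_j$. So the $n_j$ can be chosen real and smooth in $\mathfrak m$. We call the operators $\partial_1^i\partial_2^jb$ the *free derivatives*.

**LEMMA 3.2.** *Given (3.1), relation (3.2) holds at a point if and only if some $C\in I_3^\perp$ satisfies $\partial_\alpha H=\partial_\alpha\nabla^2C$ there for all $\alpha$.*

*Proof:* Write $\Omega^\alpha=(p,E,\Omega)$ and $s_\alpha=d\Omega^\alpha$. Lift $\partial_\alpha$ to smooth vector fields $\nabla_\alpha$ on the family of curves, fixing $z$ near $\infty$. Let $\mu_\alpha$ be the resulting Beltrami differentials.

By (3.1), the function $\varphi_{\alpha\beta}=\nabla_\alpha\Omega^\beta-\nabla_\beta\Omega^\alpha$ is single valued and is $O(z^{-4})$ at $\infty$. It satisfies $\bar\partial\varphi_{\alpha\beta}=\mu_\alpha s_\beta-\mu_\beta s_\alpha$, and (3.2) reads $\varphi\wedge s=0$.

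Assume (3.2). The $s_\alpha$ have no common zero, so $\varphi=\lambda\wedge s$ for smooth sections $\lambda_\alpha$ of $T\Sigma(-8\infty)$ that are holomorphic near $\infty$. Then $(\mu-\bar\partial\lambda)\wedge s=0$, so $\mu_\alpha-\bar\partial\lambda_\alpha=\nu s_\alpha$ for a single $\nu$. By (E) and Stokes' theorem, the functional $C=c_0\int\nu\,(\cdot)$ on $\mathcal R_3$ has the required property.

Conversely, given $C$, Serre duality lets us adjust the lifts so that $\mu_\alpha=\nu s_\alpha$. Then $\varphi$ is holomorphic and vanishes at $\infty$, so $\varphi=0$. **QED**

### 3.2 A bilinear system and its symbol

Let $\mathcal F=\sum_{j\ge0}\epsilon^j\mathcal F_j(\mathbf X,a)$ be a formal series in $\epsilon$ and $a$, with $\partial_a^2\mathcal F_0>0$ at $a=0$. We look for $\tau$ in the form
$$\tau=\sum_{m\in\mathbb Z^g}\exp\big[\epsilon^{-2}\mathcal F(\mathbf X,i\epsilon m)+im\cdot\zeta\big]. \tag{3.4}$$
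For $\delta\in\{0,1\}^g$, $\mathbf Z=(\mathbf X,a)$, and $\mathbf k=(\mathbf s,i\nu)$ with $\mathbf s\in\mathbb R^3$, define
$$\mathcal H_\delta[\mathcal F]=\sum_{\nu\in\mathbb Z^g+\delta/2}P(\partial_{\mathbf s})\exp\frac{\mathcal F(\mathbf Z+\epsilon\mathbf k)+\mathcal F(\mathbf Z-\epsilon\mathbf k)-2\mathcal F(\mathbf Z)}{\epsilon^2}\bigg|_{\mathbf s=0}. \tag{3.5}$$
Each coefficient in $\epsilon$ and $a$ is a convergent Gaussian sum. The expression has real coefficients and contains only derivatives of $\mathcal F$ of order at least two.

Collecting the terms with $m+m'=\mu$ in the product of two sums (3.4) gives
$$P(D)\tau\cdot\tau=\sum_{\mu\in\mathbb Z^g}e^{i\mu\cdot\zeta}\Big(e^{2\mathcal F/\epsilon^2}\,\mathcal H_{\mu\bmod2}[\mathcal F]\Big)(\mathbf X,i\epsilon\mu/2). \tag{3.6}$$
It therefore suffices to solve $\mathcal H_\delta[\mathcal F]=0$. Order by order this reads
$$(E_0)\quad\mathcal H^0_\delta(\nabla^2\mathcal F_0)=0,\qquad\qquad(E_j)\quad Q_\delta(\partial)\mathcal F_j=G_{\delta,j}\quad(j\ge1).$$
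The quadratic forms $Q_\delta$ are the linearizations of $\mathcal H_\delta^0$ at $\nabla^2\mathcal F_0$. The source $G_{\delta,j}$ depends only on $\mathcal F_0,\dots,\mathcal F_{j-1}$, and $G_{\delta,1}=0$.

The equations $\mathcal H^0_\delta(H)=0$ are Dubrovin's theta constant relations [11]. They hold on $\mathcal M$ by (2.2), so (E) gives $Q_\delta\in I_2$.

**LEMMA 3.3.** *At every point of $\mathcal M$ the $Q_\delta$ span $I_2$. Hence they generate $I$.*

*Proof:* For $\eta\in\mathbb C^{g+3}$, form $\tau_\pm$ by inserting the factor $e^{\pm\lambda\eta\cdot(\mathbf x,im)}$ in the sum (2.2). As in (3.6), the coefficient of $\lambda^2$ in $P(D)\tau_+\cdot\tau_-$ at $\mathbf x=0$ is a linear combination of the $Q_\delta(\eta)$.

Write $\log\tau_\pm=\ell^0\pm\lambda f+\frac12\lambda^2f_2+\cdots$, where $f=\eta\cdot(\mathbf x,\partial_\zeta\ell^0)$. Since $\tau_+$ itself solves $\mathcal N=0$, we have $\mathcal N'[f_2]=-12f_{xx}^2$, where $\mathcal N'$ is the linearization at $\ell^0$. The coefficient in question is then $4(\tau^0)^2Q^\zeta$, with
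$$Q^\zeta=3(f_y+f_{xx})(f_y-f_{xx})+4f_x\,(f_t+f_{xxx}+3\ell^0_{xx}f_x). \tag{3.7}$$

At the point $\eta=(dp,dE,d\Omega,\omega)/dz$ of the curve, (2.3) gives $(z-w)\mathcal K=1+(w-z)f+\cdots$. By (B),
$$f_x=\psi\psi^*,\qquad f_y+f_{xx}=2\psi_x\psi^*,\qquad f_y-f_{xx}=-2\psi\psi_x^*.$$
(Averaging the first identity over $\zeta$ gives the formula $dp=\langle\psi\psi^*\rangle dz$ of [8].) Since $Q^\zeta$ vanishes on the curve, its last factor equals $3\psi_x\psi_x^*$. Thus
$$Q^\zeta=12\big[(\psi\psi^*)(\psi_x\psi_x^*)-(\psi_x\psi^*)(\psi\psi_x^*)\big].$$

Divide $\psi$, and multiply $\psi^*$, by $\psi(0,z)$. For generic $\zeta$, with $D_\zeta$ the pole divisor of $\psi$, the functions $\psi,\psi_x$ at $\mathbf x=0$ are a basis of $H^0(\mathcal A)$, where $\mathcal A=D_\zeta+\infty$. Likewise $\psi^*dz,\psi_x^*dz$ are a basis of $H^0(L-\mathcal A)$. So $Q^\zeta$ is the determinantal quadric of the pair $(\mathcal A,L-\mathcal A)$. These $\mathcal A$ are dense in $\mathrm{Pic}^{g+1}$. By continuity, the span of the $Q_\delta$ contains this quadric whenever $\deg\mathcal A=g+1$ and $h^0(\mathcal A)=h^0(L-\mathcal A)=2$.

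We finish with a hyperplane section argument like that of [25]. A general hyperplane meets $\Sigma$ in points $\mathsf p_1,\dots,\mathsf p_{g+1},\mathsf q_1,\dots,\mathsf q_{g+1}$ in linear general position [4, Ch. III]. Split them into two halves and let $\mathcal A$ be the divisor of one half. Its quadric restricts on the hyperplane to the product of the two linear forms vanishing on the two halves.

Restrict further to the span of the $\mathsf p_k$, with coordinates $x_k$ in which the $\mathsf p_k$ are the coordinate points. The splitting that exchanges $\mathsf p_i$ and $\mathsf q_j$ gives $x_i\lambda_{ij}$, where $\lambda_{ij}$ vanishes at $\mathsf p_i$ and at the $\mathsf q_k$ with $k\ne j$. As $j$ varies, the $\lambda_{ij}$ span all linear forms vanishing at $\mathsf p_i$. We therefore obtain every $x_ix_k$ with $i\ne k$. The splitting $\{\mathsf p_k\},\{\mathsf q_k\}$ gives one more quadric, which restricts to zero on this span.

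The span of the $Q_\delta$ thus has dimension at least $\binom{g+1}2+1=\binom{g+4}2-(3g+5)=\dim I_2$. **QED**

### 3.3 Solutions at a point

**LEMMA 3.4.** *Fix a point of $\mathcal M$. The system $\mathcal H_\delta[\mathcal F]=0$ has a formal power series solution in $(\mathbf Z,\epsilon)$ with $\nabla^2\mathcal F_0(0)=H$ and with all other free derivatives of all $\mathcal F_j$ at $0$ prescribed arbitrarily. A solution of $(E_0),\dots,(E_j)$ is determined by these data for $\mathcal F_0,\dots,\mathcal F_j$.*

*Proof:* If two solutions differ, take the first $j$ at which they do and the lowest homogeneous part of the difference. It is killed by the free derivatives of its degree and by the $Q_\delta$. It vanishes by Lemma 3.3.

For existence, affine terms can be added freely, so we ignore them. Consider series $Z=\exp(q+\sum_{n\ge1}\epsilon^nP_n)$, where $P_n$ is a formal sum of monomials in $(\vec t,a)$ of degree at most $n+2$. Define the weight of a term as its degree minus its power of $\epsilon$, so that $\log Z$ has weight at most 2.

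Let $\mathcal W$ be a finite combination of coefficients of $\mathcal W^{(k)}(z)$, and let $n\ge1$ and $2\le k\le n+2$. By (C), $\epsilon^nZ^{-1}\mathcal WZ$ has weight at most 2. Hence $\exp(\epsilon^n\mathcal W)$ preserves this class of series. It fixes $P_1,\dots,P_{n-1}$ and adds $e^{-q}\mathcal We^q$ to $P_n$. At $t_4=t_5=\dots=0$,
$$e^{-q}\,\mathcal W^{(k)}(z)\,e^{q}=\Big(\frac{x\,dp+y\,dE+t\,d\Omega+a\cdot\omega}{dz}\Big)^k+\text{terms of lower degree}.$$
A form of degree $k$ kills all Laurent coefficients of the first term exactly when it vanishes on $\Sigma$. These coefficients therefore span $I_k^\perp$, and we can adjust the free derivatives of order $k$ of $P_n$ at will.

Start from $Z=e^q$ and make these adjustments for $n=1,2,\dots$, with $k$ decreasing from $n+2$ to $2$ for each $n$. By (C), $\sum_mZ(\vec t,im)e^{im\cdot\zeta}$ is a tau function for all $\zeta$. Define $\mathcal F$ by $\mathcal F(\epsilon\mathbf x,\epsilon a)=\epsilon^2\log Z(\mathbf x,a)$. By (3.6), $\mathcal H_\delta[\mathcal F](\epsilon\mathbf x,i\epsilon\mu/2)=0$ for all $\mu\equiv\delta\pmod 2$. Each coefficient in $\epsilon$ is a polynomial in $(\mathbf x,\mu)$, so $\mathcal H_\delta[\mathcal F]=0$. **QED**

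### 3.4 Solutions on $\mathcal D$

**THEOREM 3.5.** *For every localized Whitham solution there are real, smooth, localized functions $F_2(\mathbf X)$ and $\ell_n(\zeta,\mathbf X)$, the latter $2\pi$-periodic in $\zeta$, such that*
$$\ell^{(N)}=\epsilon^{-2}F+F_2+\log\theta(\epsilon^{-1}S+\zeta\,|\,B)+\sum_{n=1}^N\epsilon^n\ell_n(\epsilon^{-1}S+\zeta,\mathbf X) \tag{3.8}$$
*satisfies $\mathcal N[\ell^{(N)}]=O(\epsilon^{N+1})$ for every $N$. The estimate is uniform for $\mathbf X\in\mathcal D$ and holds for all $\mathbf x$-derivatives.*

*Proof:* We solve $(E_j)$ on $\mathcal D$ by induction on $j$.

*Reduction to an evolution system.* Put $\mathsf v_b=b\,\mathcal F_j|_{a=0}$ for $b$ in (3.3). By Lemma 3.3, the operators of order $k$ are the direct sum of the span of the free derivatives and the multiples of the $Q_\delta$. Differentiating $(E_j)$ and solving successively for the highest derivatives gives
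$$\partial^\iota\mathcal F_j|_{a=0}=\Psi_\iota\big(\mathbf X,\ \partial_1^k\partial_2^l\mathsf v_b:\ k+l+\deg b\le|\iota|\big) \tag{3.9}$$
for every multi-index $\iota$, with $\Psi_\iota$ smooth. For $j=0$ and $|\iota|=2$ this uses the implicit function theorem near $H(\mathbf X)$. For $j\ge1$ the $\Psi_\iota$ are affine in $\mathsf v$.

By both parts of Lemma 3.4, $(E_j)$ has at each point a formal solution with arbitrary free derivatives. Hence the $\Psi_\iota$ are uniquely determined. Being consequences of $(E_j)$, the relations (3.9) hold identically for these formal solutions. They contain a closed system
$$\partial_\sigma\mathsf v=\mathcal E(\mathsf v). \tag{3.10}$$

Conversely, let $\mathsf v$ be a smooth solution of (3.10), and define the $a$-derivatives of $\mathcal F_j$ by (3.9). At any point, take the formal solution whose $\hat{\mathsf v}$ has the same tangential derivatives as $\mathsf v$. Both satisfy (3.10), so $\hat{\mathsf v}$ is the Taylor series of $\mathsf v$. By (3.9) the formal solution is then the Taylor series of $\mathcal F_j$. So $(E_j)$ holds at that point.

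*The case $j=0$.* Take $\mathsf v=(F,F_\sigma,S,n_1\cdot H,\dots,n_g\cdot H)$. The components of (3.10) with $\deg b\le1$ follow from (3.1) and $\mathcal H^0_\delta(H)=0$. Those with $\deg b=2$ follow from Lemma 3.2, since $C\in I_3^\perp$ is exactly the once differentiated system $(E_0)$. We obtain $\mathcal F_0=F+a\cdot S+\frac12a\cdot Ba+\cdots$, whose coefficients differ from those of the background by localized functions.

*The case $j\ge1$.* Take $\mathcal F_1=0$. For $j\ge2$ the system (3.10) is linear with a localized source. Its $(b,b')$ entry has order at most $1+\deg b-\deg b'$. Multiplying $\mathsf v_b$ by $(1-\partial_1^2-\partial_2^2)^{-\deg b/2}$ gives a first order pseudodifferential system. Its principal part is the matrix of multiplication by $\partial_\sigma$ on $\mathcal R$ in the basis (3.3).

For real $(\eta_1,\eta_2)\ne0$, Lemma 3.1 gives $2g+2$ distinct real points $\eta$ of the cone over $\Sigma$ at which $(\partial_1,\partial_2)$ take the values $(\eta_1,\eta_2)$. The vectors $(b(\eta))_b$ form an eigenbasis with real eigenvalues $\partial_\sigma(\eta)$. They depend smoothly on $(\mathfrak m,\eta_1,\eta_2)$, even where eigenvalues cross. So the system has a smooth symmetrizer.

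Extend $\mathfrak m$ to $\mathbb R^3$ with values in our compact set and with bounded derivatives, and extend the lower order coefficients likewise. Extend the source to a Schwartz function vanishing for $\sigma\le\sigma_0$. The Cauchy problem with zero data at $\sigma=\sigma_0$ is solvable in $H^\infty(\mathbb R^2)$ on every finite $\sigma$-interval [27, Ch. IV]. Commuting with powers of $Y$ gives rapid decay. On $\mathcal D$ the function $\sigma$ is bounded above and tends to $-\infty$ as $X\to\infty$, so the solution is localized.

Finally, expand (3.4) in $\epsilon$ and take its logarithm, which is possible since $\theta>0$. The resulting series solves $\mathcal N=0$ by (3.6). Its truncation is (3.8). **QED**

We put $u^{(N)}=2\ell^{(N)}_{xx}$. Its leading term is the one displayed in (1.2).

## 4 CAUCHY KERNELS AND A COMPARISON PRINCIPLE

From now on $\tau^0,\psi,\psi^*,\mathcal K$ and $q$ refer to the background, with $\zeta$ real.

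### 4.1 A determinant solution

Let $v\in C_c^\infty(\mathbb R^2)$ be real, supported in $|x|,|y|<R$, with $|v|\le R$ and $R\ge1$. Work first at $t=0$. Let $f(x,y,z)$ be the solution, of at most exponential growth in $x$, of $f_y=f_{xx}+(u^0+v)f$ with $f=\psi(z)$ for $y\le-R$. Set
$$A(w,z)=\iint\psi^*(w)\,v\,f(z)\,dx\,dy.$$
The maximum principle gives $|A|\le\exp[CR^2(|w|^2+|z|^2)]$.

Fix $z_1$ much larger than $z_0$. Let $\Gamma_1=\{z_1+se^{\pm2\pi i/3}\}$ and $\Gamma_2=\{2z_1+se^{\pm\pi i/5}\}$, $s\ge0$, both oriented upward. The heat kernel of the background is
$$\frac1{2\pi i}\int_{\Gamma_1}\psi(x,y,w)\psi^*(x',y',w)\,dw,\qquad y>y'.$$
To see this, move $\Gamma_1$ to a vertical line and let $y\downarrow y'$. The integrand becomes $e^{w(x-x')}(1+O(1/w))$. The limit is $\delta(x-x')$ plus, for $x>x'$, a residue which vanishes by (A). Hence
$$f(z)=\psi(z)+\frac1{2\pi i}\int_{\Gamma_1}\psi(w)A(w,z)\,dw\qquad(y>R). \tag{4.1}$$

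For $t>0$ define
$$\tau_v(\mathbf x)=\tau^0(\mathbf x)\det(1+\mathsf T_{\mathbf x}),\qquad \mathsf T_{\mathbf x}(w,w')=\frac1{(2\pi i)^2}\int_{\Gamma_2}A(w,z)\,\mathcal K(\mathbf x;w',z)\,dz, \tag{4.2}$$
a Fredholm determinant on $\Gamma_1$.

**LEMMA 4.1.** *The function $\tau_v$ is analytic for $t>0$ and satisfies $P(D)\tau_v\cdot\tau_v=0$. If $t\ge1$ and $|\mathbf x|\le R$, then $|\tau_v|\le\exp(CR^{18})$ on a complex polydisc of fixed radius about $\mathbf x$.*

*Proof:* The factor $e^{-t(w'^3-z^3)}$ in $\mathcal K$ has cubic exponential decay on the contours. All other factors grow at most like the exponential of a quadratic. So the Fredholm series converges locally uniformly in complex $\mathbf x$. Its Riemann sums are tau functions by (B).

For the bound, conjugate by $e^{-c|w|^3}$ with $c$ small. The kernel is then at most $\exp(M-c'|w|^3-c'|w'|^3)$, with $M=CR^6$. Apart from this weight it is holomorphic in $w$ within distance 1 of $\Gamma_1$, with the same bound. Cut $\Gamma_1\cap\{|w|\le m\}$ into $O(m)$ short arcs and use Taylor polynomials of degree $m$ on each. This gives an approximation of rank $O(m^2)$ with error $Ce^{M-c''m}$. The singular values therefore satisfy $s_j\le Ce^{M-c'''\sqrt j}$, and $\log|\det|\le\sum_j\log(1+s_j)\le CM^3$. **QED**

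### 4.2 Approximation by Wronskians

Given $t>0$ and a large integer $n$, define $h=1/\kappa$ by $nh^3=3t$. For $0\le k<n$ put $f_k=\partial_z^kf(\kappa)/k!$ and $f_k^0=\partial_z^k\psi(\kappa)/k!$.

**LEMMA 4.2.** *As $n\to\infty$, the ratio $\mathrm{Wr}(f_k)/\mathrm{Wr}(f_k^0)$ of $x$-Wronskians at $(x',y')=(x+nh,\ y+nh^2/2)$ tends to $\det(1+\mathsf T_{\mathbf x})$.*

*Proof:* Put $\vec s=(x',y',0,\dots)-n[h]=(x,y,-t,-nh^4/4,\dots)$. As a function of $z$, $\mathcal K(\vec s;w,z)$ is proportional to $\psi^*(\vec s-[1/w],z)$. By (A), the integral of $\psi(\tilde x,y',z)\mathcal K(\vec s;w,z)$ over a circle with $z_0<|z|<\min(\kappa,|w|)$ vanishes.

Outside the circle the integrand has poles only at $w$ and $\kappa$, the latter of order $n$. Its $\tilde x$-derivatives of order less than $n$ at $\tilde x=x'$ are $O(z^{-2})$ at infinity. Therefore
$$-\mathop{\rm Res}_{z=\kappa}\psi(z)\,\mathcal K(\vec s;w,z)$$
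is the combination of the $f_k^0$ that has the same derivatives of order less than $n$ as $\psi(w)$ at $x'$.

Insert this in (4.1), which applies since $y'\to\infty$. The ratio of Wronskians becomes an $n\times n$ determinant. Use $\det(1+\mathsf{AB})=\det(1+\mathsf{BA})$ and open the circle about $\kappa$ to $\Gamma_2$. The result is $\det(1+\mathsf T_{\vec s})$, where $\mathsf T_{\vec s}$ is given by (4.2) with $\vec s$ in place of $\mathbf x$.

The kernels converge pointwise as $n\to\infty$. The cubic exponential has been replaced by $\exp\,n[G(hw')-G(hz)]$, where $G(s)=\log(1-s)+s+s^2/2$. Integrating $G'(s)=-s^2/(1-s)$ along rays gives
$$\mathrm{Re}\,G\le-\frac{c|s|^3}{1+|s|}\quad(\arg s\text{ near }\pm\tfrac{2\pi}3),\qquad \mathrm{Re}\,G\ge\frac{c|s|^3}{1+|s|}\quad(\arg s\text{ near }\pm\tfrac\pi5).$$
For small $h$ these bounds dominate the quadratic exponents, uniformly in $h$. Dominated convergence and Hadamard's inequality finish the proof. **QED**

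### 4.3 Comparison

Fix $\gamma>0$ and put $\varrho(x)=\min(1,e^{-\gamma x})$. A smooth real function $\Delta$ on $\mathbb R^2\times[0,t_1]$ is *admissible* if $\Delta,\Delta_x\to0$ as $x\to+\infty$, and $\Delta_{xx},\Delta_{xy}$ and all their derivatives are $O(\varrho)$.

**THEOREM 4.3.** *Let $\Delta$ be admissible, and suppose that for some $c>0$*
$$r[\ell^0+\Delta]\ge c\varrho,\qquad 2\Delta_{xx}|_{t=0}-v\ge c\varrho. \tag{4.3}$$
*Then $\tau_v\le\tau^0e^\Delta$ for $0<t\le t_1$. If both left sides in (4.3) are at most $-c\varrho$, then $\tau_v\ge\tau^0e^\Delta$.*

*Proof:* We treat the first case. The second follows by reversing the inequalities.

*Step 1: a discrete supersolution.* For $\vec t=(x,y,0,\dots)$ and $0\le k<n$, put $\mathbf x_k=(x-kh,\ y-kh^2/2,\ kh^3/3)$ and
$$\varphi_k^0=e^{\kappa x+\kappa^2y}\,\frac{\tau^0(\vec t-(k+1)[h])}{\tau^0(\vec t-k[h])},\qquad \varphi_k=\varphi_k^0\,e^{-h\Delta_x(\mathbf x_k)},\qquad u_k=\frac{(\partial_y-\partial_x^2)\varphi_k}{\varphi_k}.$$
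The $\varphi_k$ are positive. Define $u_k^0$ in the same way from $\varphi_k^0$. By (A), $u^0_{k+1}=u_k^0+2\partial_x^2\log\varphi_k^0$.

The function $b_k=\partial_x\log\varphi_k^0-\kappa$ satisfies $b_k=-\frac h2u^0(\mathbf x_k)+O(h^2)$ and $b_{k+1}-b_k=\frac{h^2}2u_x^0(\mathbf x_k)+O(h^3)$, uniformly. A direct computation gives
$$u_k-u_k^0=\big[2\Delta_{xx}+h(\Delta_{xxx}-\Delta_{xy})-h^2\Delta_{xx}^2+2hb_k\Delta_{xx}\big](\mathbf x_k).$$
On functions of $\mathbf x_k$, the difference in $k$ acts as
$$-h\partial_x+\tfrac{h^2}2(\partial_x^2-\partial_y)+h^3\big(\tfrac13\partial_t+\tfrac12\partial_x\partial_y-\tfrac16\partial_x^3\big)+O(h^4).$$
In the following combination the terms of order $h$ and $h^2$ cancel, leaving
$$u_{k+1}-u_k-2\partial_x^2\log\varphi_k=\tfrac{h^3}6\,r[\ell^0+\Delta](\mathbf x_k)+O\big(h^4\varrho(x-kh)\big).$$
For small $h$, (4.3) therefore gives
$$u_{k+1}\ge u_k+2\partial_x^2\log\varphi_k,\qquad u_0\ge u^0+v. \tag{4.4}$$

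*Step 2: a Chebyshev system.* By the Darboux formula in (A), $f_k^0$ is an iterated $x$-integral,
$$f_k^0=\varphi_0^0\int\frac{\varphi_1^0}{\varphi_0^0}\int\frac{\varphi_2^0}{\varphi_1^0}\cdots\int\frac{\varphi_k^0}{\varphi_{k-1}^0}.$$
The ratios are bounded, and each integral is polynomially bounded in $(x,y)$. Define $\tilde f_k$ in the same way from the $\varphi_k$. Choose each primitive to differ from the unperturbed one by $o(1)$ as $x\to+\infty$. Then $\mathrm{Wr}(\tilde f_k)=\prod\varphi_k$ and $\mathrm{Wr}(f_k^0)=\prod\varphi^0_k$.

For $x\ge0$ each ratio changes by a factor $1+O(e^{-\gamma x})$. For $x\le0$ the factor is at most $C_he^{Ch^4|x|}$, because $\Delta_{xt}=O(1+|x|)$. Also $\varphi_0/\varphi_0^0\le Ce^{Ch|x|}$. Since $nh^4=O(h)$, for small $h$ we get
$$|\tilde f_k-f_k^0|\le C_h(1+|y|)^n\,e^{-\gamma x/2}\,\psi(\kappa). \tag{4.5}$$

*Step 3: the Weyl chamber.* This step uses the determinantal structure of nonintersecting paths [19] and the interlacing operator of [28]. On $x_1<\dots<x_n$ put
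$$Z=\det\tilde f_k(x_j,y),\qquad \mathcal L_u=\partial_y-\sum_j\big(\partial_{x_j}^2+u(x_j,y)\big).$$
We claim that $Z\ge0$ and $\mathcal L_{u_0}Z\ge0$. This is clear for a single function.

Let $\mathsf d=\partial_x-\varphi_{0,x}/\varphi_0$. The functions $\mathsf d\tilde f_k$, $k\ge1$, form the same kind of system for $\varphi_1,\dots,\varphi_{n-1}$. Let $Z'$ be their determinant. Row operations give
$$Z=\mathcal JZ':=\prod_j\varphi_0(x_j)\int_{x_1}^{x_2}\!\!\cdots\int_{x_{n-1}}^{x_n}Z'(x')\prod_j\frac{dx_j'}{\varphi_0(x_j')}.$$
Put $\tilde u=u_0+2\partial_x^2\log\varphi_0$. In one variable, $\mathsf d\,\mathcal L_{u_0}=\mathcal L_{\tilde u}\,\mathsf d$ and $\mathcal L_{u_0}\varphi_0=0$. Applying this column by column gives $\mathcal L_{u_0}Z=\mathcal J\mathcal L_{\tilde u}Z'$. By (4.4) and induction, $\mathcal L_{\tilde u}Z'\ge\mathcal L_{u_1}Z'\ge0$. Since $\mathcal J$ preserves positivity, the claim follows. Hence also $\mathcal L_{u^0+v}Z\ge0$.

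Let $\mathcal U(y,y_0)$ be the one-variable heat evolution with potential $u^0+v$. All functions involved grow at most exponentially, so the maximum principle in the chamber gives
$$Z(y)\ge\det\big[\mathcal U(y,y_0)\tilde f_k(\cdot,y_0)\big](x_j).$$
Now $\psi(\kappa)$ is comparable to $e^{px+Ey}$, with $p=\kappa+O(h)$ and $E=\kappa^2+O(h)$. For small $h$ we have $E>(p-\gamma/2)^2+\|u^0+v\|_\infty$. Then (4.5) shows that $\mathcal U(y,y_0)\tilde f_k\to f_k$ as $y_0\to-\infty$. Thus $Z\ge\det f_k(x_j,y)$.

*Step 4: the limit.* Divide by the Vandermonde determinant and let the $x_j$ merge. This gives
$$\frac{\mathrm{Wr}(f_k)}{\mathrm{Wr}(f_k^0)}\le\exp\Big(-h\sum_{k<n}\Delta_x(\mathbf x_k)\Big).$$
Evaluate at the point $(x',y')$ of Lemma 4.2 and let $n\to\infty$. The exponent is a Riemann sum tending to $-\int_x^\infty\Delta_x=\Delta(\mathbf x)$. **QED**

**COROLLARY 4.4.** *As $t\downarrow0$, $\log(\tau_v/\tau^0)$ tends locally uniformly to $\Delta_0=\frac12\int_x^\infty(x'-x)\,v(x',y)\,dx'$. Thus $2\partial_x^2\log\tau_v$ has initial value $u^0+v$.*

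*Proof:* Let $\Xi''=(1+e^x)^{-1}$, with $\Xi\to0$ at $+\infty$. Take $\Delta=\Delta_0\pm(\delta+Kt)\Xi$ and $\gamma=1$. As long as $\delta+Kt\le1$, we have $r[\ell^0+\Delta]=\pm4K\Xi''+O(\varrho)$, with a constant independent of $K$. Theorem 4.3 applies for large $K$. Now let $\delta\downarrow0$. **QED**

## 5 VALIDITY AND CONCLUSIONS

### 5.1 The main theorem

**THEOREM 5.1.** *Take a localized Whitham solution of any genus $g\ge1$ on $\mathcal D$, a phase $\zeta\in\mathbb R^g$, and a number $M_0$. There is a speed $C_*$ with the following property. It depends only on $M_0$, $T_0$, and bounds for $F_{XX}$, $F_{XYY}$, $U$, $V$, $W$, $B^{\pm1}$.*

*For each $N$ there is an $N'$ such that the following holds. Let $v^\epsilon\in C_c^\infty(\mathbb R^2)$ be real and supported in $|x|,|y|<\epsilon^{-2}$, with $|v^\epsilon|\le M_0$ and*
$$|u^0+v^\epsilon-u^{(N')}|\le\epsilon^{N'}\qquad\text{for }t=0,\ X\ge X_1. \tag{5.1}$$
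*Then for small $\epsilon$, the function $u^\epsilon=2\partial_x^2\log\tau_{v^\epsilon}$ is a smooth real solution of KP-II on $\mathbb R^2\times(0,T_0/\epsilon]$, with initial value $u^0+v^\epsilon$. For every compact $\mathcal D'\subset\mathcal D\cap\{X>X_1+C_*T\}$,*
$$|\partial_{\mathbf x}^\iota(u^\epsilon-u^{(N)})|\le C\epsilon^{N+1}\qquad\text{for }\epsilon\mathbf x\in\mathcal D',\ t\ge1,\ |\iota|\le N. \tag{5.2}$$
*In particular (1.2) holds there.*

Such data exist once $M_0$ exceeds a constant determined by the same bounds. Indeed $u^{(N')}-u^0$ vanishes for large $X$ and decreases rapidly in $Y$, so it can be extended to the left and cut off.

*Proof:* Let $N'\ge12$ and write $\ell=\ell^{(N')}$. We construct barriers $\ell^\pm$ close to $\ell$ and apply Theorem 4.3.

*Step 1: making the inequality strict.* We add a Galilean acceleration, damped very far to the right. Put $\gamma=\epsilon^4$, $\eta=\epsilon^{N'-1}$, $\phi=\partial_x(\ell-q(\mathbf x,0))=O(1/\epsilon)$, and
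$$\beta=e^{-\gamma x}\Big[\gamma^{-2}(1+t)-3\big(t+\tfrac12t^2\big)\phi\Big].$$
For $\mathbf X\in\mathcal D$, the function $\beta$ and its derivatives are $O(\epsilon^{-9}e^{-\gamma x})$, while $\beta_{xx},\beta_{xxx}=O(\epsilon^{-2}e^{-\gamma x})$.

The linearization of $r$ at $\ell$ is
$$r'[\beta]=4\beta_{xxt}+\beta_{xxxxx}+12(\ell_{xx}\beta_{xx})_x+3\beta_{xyy},$$
and $r'[\phi]=\partial_xr[\ell]=O(\epsilon^{N'+1})$. The two parts of $\beta$ contribute $\pm12(1+t)\ell_{xxx}e^{-\gamma x}$, and these cancel. We obtain $r'[\beta]=(4+O(\epsilon))e^{-\gamma x}$.

The residual $r[\ell]$ is $O(\epsilon^{N'+1})$ and vanishes for large $X$. So $\ell_1^\pm=\ell\pm\eta\beta$ satisfy, for $\mathbf X\in\mathcal D$,
$$\pm r[\ell_1^\pm]\ge\eta e^{-\gamma x},\qquad \pm\big(2\ell^\pm_{1,xx}-u^0-v^\epsilon\big)\big|_{t=0}\ge\eta e^{-\gamma x}. \tag{5.3}$$

*Step 2: a front on the left.* Fix $d>0$. Write $\ell_1^\pm=\Phi+\vartheta^\pm$ with $\Phi=\epsilon^{-2}F+F_2$. Then $\vartheta^\pm=\log\theta+O(\epsilon)$ is bounded with all its derivatives. Extend $\Phi-q(\mathbf x,0)$ and $\vartheta^\pm$ to all $x$ by a smooth cutoff in $X$ that vanishes near $X\le X_1$ and equals 1 for $X\ge X_1+d$. Put
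$$\chi=(1+e^{-s})^{-1},\qquad s=x-\frac{X_1+2d}\epsilon-C_*t,\qquad M(t)=M_1+\epsilon t\,(1+\sup|F_{XYY}|).$$
Every derivative of $\chi$ in $s$ is $O(\chi')$, and $\chi'=\chi(1-\chi)$. Define
$$\ell^\pm=\Phi+G^\pm+\chi\vartheta^\pm,\qquad G^\pm_{xx}=(1-\chi)(\pm M-\Phi_{xx}),$$
with $G^\pm\to0$ as $x\to+\infty$. The functions $\ell^\pm-\ell^0$ are admissible. One finds
$$\ell^\pm_{xx}=\chi\,\ell^\pm_{1,xx}\pm M(1-\chi)+2\chi'\vartheta_x^\pm+\chi''\vartheta^\pm, \tag{5.4}$$
$$\ell^\pm_{xyy}=\chi\,\ell^\pm_{1,xyy}+\chi'\vartheta^\pm_{yy}+\int_x^\infty\chi'\,\Phi_{xyy}\,dx'.$$
The last integral has modulus at most $\epsilon(1-\chi)(\sup|F_{XYY}|+o(1))$.

Insert these in $r[\ell]=4\ell_{xxt}+\ell_{xxxxx}+12\ell_{xx}\ell_{xxx}+3\ell_{xyy}$. For $X\ge X_1+d$ we get
$$\pm r[\ell^\pm]\ge\pm\chi\,r[\ell_1^\pm]+2\epsilon(1-\chi)+\chi'\big[4C_*(M-C_1)-C_1(1+M)^2\big],$$
where $C_1$ depends only on the bounds listed in the theorem. For $X\le X_1+d$ we have $\chi\le e^{-d/\epsilon}$. The terms containing $\chi$ are then negligible, and $\pm r[\ell^\pm]\ge\epsilon$.

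Choose $M_1>C_1+1$ so large that (5.3) and (5.4) give the initial inequality in (4.3) on the whole plane. Then choose $C_*$ so that the bracket is positive for $t\le T_0/\epsilon$. Theorem 4.3 yields
$$\ell^-\le\log\tau_{v^\epsilon}\le\ell^+\qquad\text{on }\mathbb R^2\times(0,T_0/\epsilon].$$
In particular $\tau_{v^\epsilon}>0$. Together with Lemma 4.1 and Corollary 4.4, this proves the first assertion.

For $X\ge X_1+3d+C_*T$ we have $1-\chi\le e^{-d/\epsilon}$. Hence, in that region,
$$e:=\log\tau_{v^\epsilon}-\ell=O(\epsilon^{N'-10}). \tag{5.5}$$

*Step 3: derivatives.* Take $d$ so small that this region contains a neighborhood of $\mathcal D'$ in $\mathcal D$. Let $\epsilon\mathbf x\in\mathcal D'$ and $t\ge1$. Choose a real cube of small fixed side that contains $\mathbf x$ and lies in the region.

Let $\lambda$ be the affine Taylor polynomial of $\ell$ at $\mathbf x$. By (5.5), $\tau_{v^\epsilon}e^{-\lambda}$ is bounded above and below on the cube. By Lemma 4.1 with $R=\epsilon^{-2}$, it is bounded by $\exp(C\epsilon^{-36})$ on a larger complex polydisc. Its Taylor polynomial of some degree $O(\epsilon^{-36})$ therefore approximates it on the cube to within 1 in any fixed $C^k$ norm.

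Markov's inequality for polynomials now gives $\|e\|_{C^k}=O(\epsilon^{-72k})$ on the cube. By interpolation,
$$\|e\|_{C^k}\le C\|e\|_{C^0}^{1/2}\|e\|_{C^{2k}}^{1/2}=O\big(\epsilon^{(N'-10)/2-72k}\big).$$
Take $k=N+2$ and $N'$ large. Since $u^{(N')}-u^{(N)}=O(\epsilon^{N+1})$ with all derivatives, (5.2) follows. **QED**

**COROLLARY 5.2.** *Let a Whitham solution be given on $\mathbb R^2\times[0,T_0]$, localized on each region $X\ge X_1$, with the quantities listed in Theorem 5.1 bounded. Then for every $N$ and every compact $\mathcal D'\subset\mathbb R^2\times[0,T_0]$ there are exact solutions of KP-II satisfying (5.2).*

*Proof:* The speed $C_*$ does not depend on $X_1$, so $X_1$ can be taken sufficiently negative. **QED**

### 5.2 Concluding remarks

**REMARK 5.3.** The product $\psi\psi^*$ and the kernel $\mathcal K$, which produce the Whitham equations in [8], also supply the proof of their validity. The identity $(\psi\psi^*)(\psi_x\psi_x^*)=(\psi_x\psi^*)(\psi\psi_x^*)$ generates the symbol of the system for all higher corrections. The kernel gives the exact solution (4.2). No step divides by a combination of wave numbers or frequencies, so the modulation may pass through any resonance.

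**REMARK 5.4.** The theorem has the following limits. The smooth Whitham solution is a hypothesis, and nothing is claimed after it breaks or after $\Sigma$ degenerates. The initial data are prepared as in (5.1), and the speed $C_*$ is not sharp. The exact solution is the one given by (4.2); we do not discuss uniqueness classes. Finally, Theorem 4.3 rests on the maximum principle for the heat operator, so the proof does not apply to KP-I.
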